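# Hardness of properly learning convex sets under Gaussian marginals

Claude

*Autonomous unpublished manuscript*

## Abstract

Call a learner for convex sets *proper* if its hypothesis is a convex set, described by any program that decides membership. This work asks how much time proper learning takes when the input is a standard Gaussian in $\mathbb R^d$.

Polynomial regression learns convex sets improperly in time $2^{\tilde O(\sqrt d)}$. Monotone Boolean functions, their usual discrete analogue, can be learned properly in that time by local correction. For convex sets, the known proper learners need time exponential in $d$.

We show that this gap is inherent under a standard average-case assumption. If noisy 3-XOR with $d\cdot\mathrm{polylog}(d)$ equations requires time $2^{d^{1-o(1)}}$, then so does properly learning convex sets to error $1/\mathrm{polylog}(d)$. This holds with noiseless labels and membership queries, and it extends to Lipschitz convex functions.

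The reduction has three ingredients:

- a) a Gaussian smoothing certificate, whose radius is larger by a factor of $\sqrt d$ when the hypothesis is convex,
- b) a random polynomial with a violation of convexity planted at three collinear points, and
- c) a simulator that produces this polynomial, together with any one of the three points, from a noisy 3-XOR instance.

## 1 Introduction

A hypothesis is a proper approximation of a convex set if it has small error and is itself convex. Writing $\gamma$ for the standard Gaussian measure on $\mathbb R^d$, we define the error of a hypothesis $C$ on a target $K$ as
$$\gamma(C\triangle K)=\Pr_{x\sim\gamma}[x\text{ lies in exactly one of }C,K].$$
Convexity is what allows one to optimize over a hypothesis or sample from it. Unlike accuracy, it constrains the hypothesis at every point.

Convex sets can be learned to error $\varepsilon$ in time $d^{O(\sqrt d/\varepsilon^4)}$, and $2^{\Omega(\sqrt d)}$ examples are necessary [KOS08]. That algorithm outputs a polynomial threshold function, which need not be convex. With unlimited computation, the same number of examples suffices for proper learning [CFSS17]. As for time, the convex hull of $(d/\varepsilon)^{O(d)}$ positive examples is accurate, and we know of no proper learner running in time $2^{o(d)}$.

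Monotone functions were once in the same position. There the gap was closed by attaching a *local corrector* to the improper hypothesis [LRV22, LV23]. Lange and Vasilyan [LV25] later used a corrector based on Gaussian smoothing to obtain adversarially robust hypotheses in $\mathbb R^d$. One might therefore expect a proper learner for convex sets with running time $2^{\tilde O(\sqrt d)\cdot\mathrm{poly}(1/\varepsilon)}$.

We use the smoothing argument to prove the opposite. It shows that an accurate convex hypothesis must be correct even on certain exponentially rare points. A program with that property can solve a problem believed to be hard.

### 1.1 Main result

Our main result is a reduction (Algorithm 1) from noisy 3-XOR, also called sparse learning parity with noise.

**Theorem 1 (Hardness of proper learning, informal).** *Assume that noisy 3-XOR with $d\cdot\mathrm{polylog}(d)$ equations requires time $2^{d^{1-o(1)}}$ (Conjecture 5). Let $c>0$. No algorithm running in time $2^{d^{1-c}}$, given examples and membership queries for a convex set $K$, outputs with probability $0.9$ a program for a set $C$ with these properties:*

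- ***Accuracy:*** $\gamma(C\triangle K)\le(\ln d)^{-41}$.
- ***Convexity:*** *$C$ is convex.*
- ***Efficient evaluation:*** *the program decides membership in $C$ in time $2^{d^{1-c}}$.*

At this accuracy, the time complexity is therefore $2^{d^{1/2+o(1)}}$ for improper learning and, under the assumption, $2^{d^{1\pm o(1)}}$ for proper learning.

### 1.2 Technical overview and intermediate results

Our targets are perturbed balls. They are sublevel sets, inside a large cube, of
$$F(z)=\tfrac12(\|z\|^2-d)+T(z),$$
where $T$ is a sparse random polynomial of degree 8. At typical points $|F|=O(\sqrt d)$. Call a point *high* if $F\ge\beta d$ there, where $\beta=1/\mathrm{polylog}(d)$. High points are exponentially rare, so accuracy alone says nothing about their labels.

#### 1.2.1 A smoothing certificate for convex hypotheses (Theorem 10)

The corrector of [LV25] rests on the following observation. Gaussians of scale $\sigma$ whose centers are $O(\sigma)$ apart are statistically close. A bound on one noise probability therefore controls every adversarial shift of that length.

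We apply this to the local error of a convex hypothesis $C$ around a point $a$. Suppose $C$ contains a high point $y$ at distance $O(\sigma\sqrt d)$ from $a$. Move the Gaussian cloud around $a$ a $1/\sqrt d$ fraction of the way toward $y$. This is a shift of length $O(\sigma)$. It keeps points of $C$ inside $C$, and it pushes points near the boundary of $K$ out of $K$. Hence the local error at $a$ cannot have been small.

It follows that the high points of an accurate convex hypothesis have measure $e^{-\Omega(\beta d)}$.

#### 1.2.2 Planting a violation of convexity (Theorem 11)

We use three distributions on $T$.

- In the *null* model, the coefficients have uniformly random signs. An accurate hypothesis accepts most Gaussian points.
- In the *tilted* model, the signs are slightly biased so that one chosen point is high. The bias costs much less than $\beta d$ in relative entropy. By the smoothing certificate, an accurate convex hypothesis rejects that point.
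- In the *backdoored* model, a much stronger bias places a high point at the midpoint of two ordinary points.

#### 1.2.3 Simulating one point at a time (Theorem 12, Algorithm 2)

The backdoor is a polynomial in two hidden directions. We choose it so that its expansion around each of the three points has no terms of degree one or two. Terms of degree three and higher can be generated from noisy 3-XOR equations.

Seen from either endpoint, the backdoored model then looks null. Seen from the midpoint, it looks tilted. An efficient learner must accept both endpoints and reject the midpoint, which a convex hypothesis cannot do.

### 1.3 Convex functions and constant error

Lipschitz convex functions can be properly learned from $d^{O(1/\varepsilon^2)}$ Gaussian samples [FMMN25]. Rounding at a random threshold, as in [LV25], shows that the running time cannot match this bound.

**Corollary 2 (Convex regression).** *Assume Conjecture 5. There is a constant $B$ such that, for every $c>0$, no algorithm properly learns 1-Lipschitz convex functions to $L^1(\gamma)$ error $(\ln d)^{-B}$ in time $2^{d^{1-c}}$, even with value queries.*

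We do not obtain hardness at constant error from noisy 3-XOR. We do obtain it from a less standard problem, a mixed-order version of tensor PCA [RM14]. Its input is
$$Y_j=\lambda d^{-(j-1)/2}s^{\otimes j}+G_j,\qquad j=3,\dots,8,$$
where $s$ is uniform in $\{\pm1\}^d$ and the $G_j$ have independent standard Gaussian entries. The task is to distinguish this input from pure noise. For a single order and constant $\lambda$, low-degree calculations predict nearly exponential hardness [KWB19].

**Theorem 3 (Constant error).** *There are absolute constants $\varepsilon_0,c,\lambda>0$ such that a proper learner for convex sets with error $\varepsilon_0$ and time $N\le2^{cd}$ solves this detection problem in time $N\cdot\mathrm{poly}(d)$, with advantage $1/10$ for all large $d$.*

Both statements are proved in Appendix D.

### 1.4 Related work

**Proper learning under the Gaussian.** Efficient proper learners are known for halfspaces [DKKTZ21] and for functions of a few halfspaces [TV26]. The work of [DNS24] studies how many facets a polytope needs to approximate a convex set. Our lower bound does not restrict the form of the hypothesis.

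**Hardness of learning.** Classical hardness results for proper learning, such as [PV88, KS08], fix a representation and choose a worst-case distribution. Hardness results for improper learning, such as [DV21], allow any representation, but for our problem such results cannot exceed the upper bound of [KOS08]. Deciding whether a quartic polynomial is convex is NP-hard [AOPT13]. That does not rule out finding a nearby convex function.

**Sources of our techniques.** We take the smoothing argument from [LV25], which builds on [LAGHJ19, CRK19]. Hiding a worst-case violation from efficient observers is the theme of undetectable backdoors [GKVZ22] and of quiet planting [BKW20]. Combining parity equations along a shared variable goes back at least to [BKW03]. Our Hessian estimate follows the method of [FKS89].

## 2 Preliminaries

Throughout, $d$ is sufficiently large and $\ell=\ln d$. Unmarked norms are Euclidean or operator norms. As usual in Gaussian learning, algorithms work with real numbers and can sample Gaussians.

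### 2.1 Learning model and hardness assumption

**Definition 4 (Proper learner).** A proper learner with error $\varepsilon$ and time $N$ receives labeled Gaussian examples and membership queries for a convex set $K$. In time $N$ it outputs a program that decides membership in a set $C$ in time $N$. With probability at least $0.9$, the set $C$ is convex and $\gamma(C\triangle K)\le\varepsilon$. Nothing is required if the target is not convex. Proper learners for convex functions are defined in the same way.

A *noisy $k$-XOR equation of bias $\eta$* with secret $s\in\{\pm1\}^d$ consists of independent uniform indices $i_1,\dots,i_k\in[d]$ and a sign with conditional mean $\eta s_{i_1}\cdots s_{i_k}$. A *planted* instance consists of independent equations with one uniform secret. In a *random* instance the signs are uniform and independent. The *advantage* of an algorithm is the difference between its acceptance probabilities in the two cases.

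**Conjecture 5 (Noisy 3-XOR).** *There is $\eta\in(0,1)$ such that, for all constants $B,c>0$, no algorithm running in time $2^{d^{1-c}}$ has advantage $1/10$ on $d\ell^B$ noisy 3-XOR equations of bias $\eta$ for all large $d$.*

This is a subexponential form of the assumptions in [Fei02, Ale03]. It agrees with the known algorithms [RRS17] and sum-of-squares lower bounds [KMOW17].

### 2.2 Perturbed balls

Let $Q\subseteq\mathbb R^d$ be a convex set containing $0$, let $T$ be a homogeneous polynomial of degree 8, and let $t\in[4,5]$. We write
$$F(z)=\tfrac12(\|z\|^2-d)+T(z),\qquad K=\{z\in Q:F(z)\le t\sqrt d\}.\tag{1}$$

**Definition 6 (Regularity).** The polynomial $T$ is *regular on $Q$* if

1. $\|\nabla^2T\|\le1/2$ on $Q$, and
2. at least $99\%$ of unit vectors $v$ satisfy both $2\sqrt d\,v\in Q$ and $|T(\sqrt d\,v)|\le\sqrt d$.

If $T$ is regular, then $K$ is convex.

### 2.3 Three random polynomials

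We fix $Q=[-\ell,\ell]^d$ and the parameters
$$L=\ell^{10},\quad \kappa=\frac{10^{-7}}L,\quad \beta=\frac{\kappa}{100L},\quad \alpha=\sqrt\beta,\quad \rho=\cos\alpha,$$
$$\Lambda=\frac{18}{\beta^4},\quad \zeta=\frac{\alpha}{2\Lambda},\quad D=\left\lceil(256\Lambda/\eta^6)^2\right\rceil,\quad m=Dd.$$
All of them except $m$ lie between $1/\mathrm{polylog}(d)$ and $\mathrm{polylog}(d)$.

Let $R_1\theta_1,\dots,R_d\theta_d$ be independent standard Gaussian vectors in $\mathbb R^2$, with $R_i\ge0$ and $\|\theta_i\|=1$. For an angle $\omega$, put
$$u_\omega=(\cos\omega,\sin\omega),\qquad p^\omega_i=\langle\theta_i,u_\omega\rangle,\qquad x^\omega_i=R_i\,p^\omega_i.$$
Each $x^\omega$ has law $\gamma$, and
$$\tfrac12(x^{\alpha}+x^{-\alpha})=\rho x^0.\tag{2}$$

For a symmetric 8-linear form $\Phi$ on $\mathbb R^2$, let $\|\Phi\|$ be its largest absolute value on unit vectors.

**Definition 7 (The model with form $\Phi$).** Suppose $\|\Phi\|\le\Lambda$. Given $\theta$, draw $m$ independent pairs $(e,\xi)$. Here $e$ is uniform in $[d]^8$, and $\xi$ is a sign with conditional mean $\Phi(\theta_{e_1},\dots,\theta_{e_8})/\sqrt D$. Set
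$$T(z)=\frac1{L\sqrt D}\sum_{(e,\xi)}\xi\,z_{e_1}\cdots z_{e_8}.$$

A form is determined by the polynomial $P(w)=\Phi(w,\dots,w)$. We use three choices:

- **Null:** $P=0$.
- **Tilted:** $P=\kappa w_1^8$.
- **Backdoored:** $P=\kappa\,(w_1^2-w_2^2\cot^2\alpha)^3\,(w_1^2+3w_2^2\cot^2\alpha)$.

The form associated with a monomial has norm at most 1, and
$$(1-h^2)^3(1+3h^2)=1-6h^4+8h^6-3h^8.\tag{3}$$
The backdoored form therefore has norm at most $18\kappa\cot^8\alpha\le\Lambda$.

### 2.4 Miscellaneous

**Fact 8.** *The following bounds are standard.*

- *(a) $\Pr_{x\sim\gamma}[\|x\|>\sqrt d+r]\le e^{-r^2/2}$.*
- *(b) If two measurable sets $A,A'$ are at distance at least $r$, then $\gamma(A)\gamma(A')\le e^{-r^2/4}$ [Mau91].*
- *(c) For distributions $\mu,\nu$ and an event $\mathcal E$, we have $\mu(\mathcal E)\le(\mathrm{KL}(\mu\|\nu)+\ln2)/\ln(1/\nu(\mathcal E))$.*

## 3 Results and pseudocode of our main reduction

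The following theorem implies Theorem 1.

**Theorem 9 (Advantage and complexity of Algorithm 1).** *For each $\eta\in(0,1)$ there is a constant $B$ with the following property. Suppose $\mathcal A$ is a proper learner with error $\ell^{-41}$ and time $N\le\exp(d/\ell^B)$. Then Distinguish uses at most $d\ell^B$ noisy 3-XOR equations of bias $\eta$, runs in time $N\cdot\mathrm{poly}(d)$, and has advantage at least $1/10$.*

**Algorithm 1: Distinguish**

*Input:* $21m$ equations. *Uses:* the learner $\mathcal A$.

1. Draw $\omega$ uniformly from $\{-\alpha,0,\alpha\}$ and $t$ uniformly from $[4,5]$.
2. Let $(T,p,x)$ be the output of Simulate$(\omega)$ (Algorithm 2).
3. Run $\mathcal A$, labeling its examples and queries by the set $K$ in (1). Let $C$ be its hypothesis. Stop any computation of $\mathcal A$ or $C$ after $N$ steps.
4. If $\omega=\pm\alpha$, raise an *alarm* if some labeled point $z\in Q$ has $|\langle p,z\rangle|>\zeta d$. Accept if there is an alarm or if $x\notin C$.
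5. If $\omega=0$, accept if $\rho x\in C$.

The analysis uses three theorems, proved in Appendices A, B and C respectively.

**Theorem 10 (Accurate convex hypotheses contain few high points).** *There is an absolute constant $c_0\in(0,1)$ with the following property. Let $T$ be regular on a convex set $Q\ni0$, and let $F,K$ be as in (1). Let $d^{-1/4}\le\beta\le1/25$ and $\rho=\cos\sqrt\beta$. Then:*

- *(a) $\gamma(K)\ge0.97$.*
- *(b) Every convex set $C$ with $\gamma(Q\cap(C\triangle K))\le c_0\beta^2$ satisfies*
$$\Pr_{x\sim\gamma}\big[\rho x\in C\cap Q\text{ and }F(\rho x)\ge\beta d\big]\le e^{-\beta d/500}.$$

**Theorem 11 (Properties of the three models).** *Each of (a)–(c) holds with probability $1-o(1)$.*

- *(a) In the null and tilted models, $T$ is regular on $Q$.*
- *(b) In the backdoored model, $\|\nabla^2T\|\le1/2$ on the convex set*
$$W=\{z\in Q:\ |\langle p^{\alpha},z\rangle|\le\zeta d,\ |\langle p^{-\alpha},z\rangle|\le\zeta d\}.$$
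- *(c) In the tilted model, $\rho x^0\in Q$ and $F(\rho x^0)\ge\beta d$.*

*Moreover, the law of $(\theta,R,T)$ in the tilted model has relative entropy at most $\kappa^2d$ with respect to its law in the null model.*

**Theorem 12 (Correctness of Algorithm 2).** *Simulate$(\omega)$ runs in polynomial time. Up to total variation distance $o(1)$, its output has the law of $(T,p^\omega,x^\omega)$ in the following model:*

| Input | $\omega=\pm\alpha$ | $\omega=0$ |
|---|---|---|
| planted | backdoored | backdoored |
| random | null | tilted |

### 3.1 Proof of Theorem 9

The bounds on time and on the number of equations are immediate. By Theorem 12, we may assume that the simulation is exact, at a cost of $o(1)$ in advantage. For each kind of input, we bound the sum of the acceptance probabilities of the three branches $\omega=-\alpha,0,\alpha$.

**Planted input.** Couple the branches so that they use the same sample of the backdoored model, the same $t$, and the same examples and coins for $\mathcal A$. They then obtain the same hypothesis $C$.

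By Theorem 11(b), the set $K\cap W$ is convex with probability $1-o(1)$. Consider a second run of $\mathcal A$, with the same randomness, on the target $K\cap W$. It outputs a convex set with probability at least $0.88$. We claim that some branch accepts whenever this happens.

If either outer branch raises an alarm, that branch accepts. Otherwise no labeled point lies in $Q\setminus W$. The two runs then coincide, so $C$ is convex. By (2), either $x^\alpha\notin C$, or $x^{-\alpha}\notin C$, or $\rho x^0\in C$. Thus the three acceptance probabilities sum to at least $0.88$.

**Random input.** Call a run *good* if $T$ is regular, $C$ is convex, and $\gamma(Q\cap(C\triangle K))\le c_0\beta^2$. We have $\ell^{-41}\le c_0\beta^2$. By Theorem 11(a), a run in the null or tilted model is therefore good with probability at least $0.88$.

Let $\omega=\pm\alpha$. The model is null, so the run of $\mathcal A$ is independent of $(p,x)$. The entries of $p$ are independent, have mean zero, and lie in $[-1,1]$. By Hoeffding's inequality, an alarm has probability at most
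$$2N\exp\big(-\zeta^2d/(2\ell^2)\big),$$
which is $o(1)$ for a large enough $B$. On a good run, Theorem 10(a) gives $\gamma(C)\ge0.97-c_0\beta^2$. So each outer branch accepts with probability at most $0.16$.

Now let $\omega=0$, so that the model is tilted. Let $\mathcal E$ be the event that the run is good, $\rho x\in C\cap Q$, and $F(\rho x)\ge\beta d$. If the model were null, then $x$ would be independent of $(T,t,C)$, and Theorem 10(b) would give $\Pr[\mathcal E]\le e^{-\beta d/500}$. Running $\mathcal A$ does not increase relative entropy. By Fact 8(c), in the tilted model
$$\Pr[\mathcal E]\le\frac{\kappa^2d+\ln2}{\beta d/500}=0.005+o(1).$$
Together with Theorem 11(c), this shows that the middle branch accepts with probability at most $0.12+0.005+o(1)\le0.13$.

The three probabilities sum to at most $0.45$. The advantage is at least $(0.88-0.45)/3-o(1)>1/10$. ∎

## References

- [Ale03] M. Alekhnovich. More on average case vs approximation complexity. FOCS 2003.
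- [AOPT13] A. A. Ahmadi, A. Olshevsky, P. Parrilo, J. Tsitsiklis. NP-hardness of deciding convexity of quartic polynomials and related problems. *Mathematical Programming*, 2013.
- [BKW03] A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. *JACM*, 2003.
- [BKW20] A. Bandeira, D. Kunisky, A. Wein. Computational hardness of certifying bounds on constrained PCA problems. ITCS 2020.
- [CFSS17] X. Chen, A. Freilich, R. Servedio, T. Sun. Sample-based high-dimensional convexity testing. arXiv:1706.09362.
- [CRK19] J. Cohen, E. Rosenfeld, Z. Kolter. Certified adversarial robustness via randomized smoothing. ICML 2019.
- [DKKTZ21] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, N. Zarifis. Agnostic proper learning of halfspaces under Gaussian marginals. COLT 2021.
- [DNS24] A. De, S. Nadimpalli, R. Servedio. Gaussian approximation of convex sets by intersections of halfspaces. FOCS 2024.
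- [DV21] A. Daniely, G. Vardi. From local pseudorandom generators to hardness of learning. COLT 2021.
- [Fei02] U. Feige. Relations between average case complexity and approximation complexity. STOC 2002.
- [FKS89] J. Friedman, J. Kahn, E. Szemerédi. On the second eigenvalue of random regular graphs. STOC 1989.
- [FMMN25] R. Ferreira Pinto Jr., C. Marcussen, E. Mossel, S. Nadimpalli. Learning and testing convex functions. arXiv:2511.11498.
- [GKVZ22] S. Goldwasser, M. Kim, V. Vaikuntanathan, O. Zamir. Planting undetectable backdoors in machine learning models. FOCS 2022.
- [KMOW17] P. Kothari, R. Mori, R. O'Donnell, D. Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.
- [KOS08] A. Klivans, R. O'Donnell, R. Servedio. Learning geometric concepts via Gaussian surface area. FOCS 2008.
- [KS08] S. Khot, R. Saket. On hardness of learning intersection of two halfspaces. STOC 2008.
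- [KWB19] D. Kunisky, A. Wein, A. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv, 2019.
- [LAGHJ19] M. Lécuyer, V. Atlidakis, R. Geambasu, D. Hsu, S. Jana. Certified robustness to adversarial examples with differential privacy. IEEE S&P 2019.
- [LRV22] J. Lange, R. Rubinfeld, A. Vasilyan. Properly learning monotone functions via local correction. FOCS 2022.
- [LV23] J. Lange, A. Vasilyan. Agnostic proper learning of monotone functions: beyond the black-box correction barrier. FOCS 2023.
- [LV25] J. Lange, A. Vasilyan. Robust learning of halfspaces under log-concave marginals. arXiv, May 2025.
- [Mau91] B. Maurey. Some deviation inequalities. *GAFA*, 1991.
- [PV88] L. Pitt, L. Valiant. Computational limitations on learning from examples. *JACM*, 1988.
- [RM14] E. Richard, A. Montanari. A statistical model for tensor PCA. NIPS 2014.
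- [RRS17] P. Raghavendra, S. Rao, T. Schramm. Strongly refuting random CSPs below the spectral threshold. STOC 2017.
- [TV26] S. Tikhonov, A. Vasilyan. Proper agnostic learning of functions of halfspaces under Gaussian marginals. arXiv:2605.27594.

## A Analysis of the smoothing certificate

This section proves Theorem 10. Define the error region and a thin layer inside the boundary of $K$:
$$E=Q\cap(C\triangle K),\qquad S=\{z\in Q:(t-\beta/2)\sqrt d<F(z)\le t\sqrt d\}.$$

### A.1 The measure of the target and its boundary layer

**Claim 13.** *We have $\gamma(K)\ge0.97$ and $\gamma(S)\ge c_1\beta$, for an absolute constant $c_1\in(0,1)$.*

*Proof.* Fix a unit vector $v$ as in Definition 6(2). For $0\le r\le\sqrt d+7$ we have $rv\in Q$, and homogeneity gives $|T(rv)|\le1.1\sqrt d$. Hence $F(rv)\le4\sqrt d$ for all $r\le\sqrt d+2.8$. The length and direction of a Gaussian vector are independent, so Fact 8(a) gives $\gamma(K)\ge0.99\cdot0.98\ge0.97$.

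At $r=\sqrt d+7$ we have $F(rv)>5\sqrt d$. So $F(r^*v)=t\sqrt d$ for some $r^*\in[\sqrt d+2.8,\sqrt d+7]$. On $[\sqrt d,\sqrt d+7]$, the derivative of $F(rv)$ is within $9$ of $r$, and so lies in $(0,2\sqrt d)$. It follows that $rv\in S$ for $r\in[r^*-\beta/4,r^*]$. The density of $\|x\|$ on $[\sqrt d,\sqrt d+7]$ is at least an absolute constant, which gives the second bound. ∎

### A.2 The certificate at one point

Let $\sigma=\sqrt\beta/10$. For $a\in\mathbb R^d$ and $g\sim\gamma$, define
$$\mathrm{err}(a)=\Pr[a+\sigma g\in E],\qquad \mathrm{lay}(a)=\Pr\big[a+\sigma g\in S,\ \|g\|\le2\sqrt d\big].$$
Call $a$ *certified* if $\mathrm{lay}(a)>405\sqrt{\mathrm{err}(a)}$.

**Lemma 14.** *If $a$ is certified, then no $y\in C\cap Q$ satisfies both $\|y-a\|\le3\sigma\sqrt d$ and $F(y)\ge\beta d$.*

*Proof.* Suppose such a $y$ exists. Put $h=1/\sqrt d$ and
$$X=a+\sigma g,\qquad X'=(1-h)X+hy.$$
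With probability at least $\mathrm{lay}(a)-\mathrm{err}(a)$, we have $X\in S\setminus E$ and $\|g\|\le2\sqrt d$. We show that $X'\in E$ on this event.

Since $X\in K\setminus E$, we have $X\in C\cap Q$. Convexity gives $X'\in C\cap Q$. Next, $\|y-X\|^2\le25\sigma^2d=\beta d/4$. Since $\nabla^2F\preceq\frac32I$ on $Q$,
$$\langle\nabla F(X),y-X\rangle\ge F(y)-F(X)-\tfrac34\|y-X\|^2\ge\beta d-5\sqrt d-\tfrac3{16}\beta d\ge\tfrac12\beta d.$$
As $F$ is convex on $Q$, we get $F(X')\ge F(X)+\beta\sqrt d/2>t\sqrt d$. Thus $X'\notin K$, and so $X'\in E$. Therefore
$$\Pr[X'\in E]\ge\mathrm{lay}(a)-\mathrm{err}(a).$$

On the other hand, $(X'-a)/\sigma$ has law $\mathcal N(\mu,bI)$, where $\mu=h(y-a)/\sigma$ and $b=(1-h)^2$. Here $\|\mu\|\le3$ and $b(2-b)\ge1-4/d$. Its likelihood ratio with respect to $\gamma$ has second moment
$$\big(b(2-b)\big)^{-d/2}\exp\Big(\frac{\|\mu\|^2}{2-b}\Big)\le(1-4/d)^{-d/2}e^9\le e^{12}.$$
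By Cauchy–Schwarz, $\Pr[X'\in E]\le e^6\sqrt{\mathrm{err}(a)}$. Hence $\mathrm{lay}(a)\le(1+e^6)\sqrt{\mathrm{err}(a)}$, and $a$ is not certified. ∎

### A.3 Proof of Theorem 10

Part (a) is in Claim 13. For part (b), set $c_0=(c_1/1620)^2$.

Let $a=\sqrt{1-\sigma^2}\,a'$ with $a'\sim\gamma$, so that $a+\sigma g\sim\gamma$. Claim 13, Fact 8(a) and Jensen's inequality give
$$\mathbb E\Big[\mathrm{lay}(a)-405\sqrt{\mathrm{err}(a)}\Big]\ge c_1\beta-e^{-d/2}-405\sqrt{c_0}\,\beta\ge c_1\beta/2.$$
The quantity in brackets is at most 1. So the set $A'$ of those $a'$ for which $a$ is certified has measure at least $c_1\beta/2$.

Let
$$A=\{x:\|x\|\le2\sqrt d,\ \rho x\in C\cap Q,\ F(\rho x)\ge\beta d\}.$$
Both $\rho$ and $\sqrt{1-\sigma^2}$ lie in $[1-\sigma,1]$. If some $x\in A$ and $a'\in A'$ were within distance $\sigma\sqrt d$, we would have
$$\|\rho x-a\|\le\sigma\|x\|+\|x-a'\|\le3\sigma\sqrt d,$$
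contradicting Lemma 14. Fact 8(b) now gives $\gamma(A)\le\frac2{c_1\beta}e^{-\beta d/400}$. Adding $e^{-d/2}$ for the event $\|x\|>2\sqrt d$, and using $\beta\ge d^{-1/4}$, we obtain a total of at most $e^{-\beta d/500}$. ∎

## B Analysis of the three models

Write $\bar\theta(z)=\frac1d\sum_iz_i\theta_i\in\mathbb R^2$. Then $\|\bar\theta(z)\|\le\|z\|/\sqrt d$. In the model with form $\Phi$, for each fixed $z$,
$$\bar T(z):=\mathbb E[T(z)\mid\theta]=\frac dL\,P(\bar\theta(z)),\qquad \mathrm{Var}[T(z)\mid\theta]\le\frac d{L^2}\Big(\frac{\|z\|^2}d\Big)^8.\tag{4}$$
Differentiating the first expression twice gives
$$\|\nabla^2\bar T(z)\|\le\frac{56}L\,\|\Phi\|\,\|\bar\theta(z)\|^6.\tag{5}$$

### B.1 Concentration of the Hessian

**Lemma 15.** *In each model, the following hold with probability $1-o(1)$. Every index appears at most $2D$ times in each of the eight positions, and $\|\nabla^2(T-\bar T)\|\le1/4$ on $Q$.*

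*Proof.* The first statement is a Chernoff bound, since $D\ge\ell^2$. For the second, condition on $\theta$. Let $Z(v,w,z^3,\dots,z^8)$ be the sum
$$\sum_{(e,\xi)}\xi\,v_{e_1}w_{e_2}z^3_{e_3}\cdots z^8_{e_8}$$
minus its expectation. We first show that, with probability $1-o(1)$,
$$|Z|\le20\sqrt{\ell D}\,\|v\|\|w\|\quad\text{for all }v,w\in\{0,\pm1\}^d\text{ and }z^3,\dots,z^8\in\{\pm1\}^d.\tag{6}$$

Let $U,V$ be the supports of $v,w$. By symmetry, assume their sizes satisfy $1\le a\le b$. Let $M$ count the pairs $(e,\xi)$ with $(e_1,e_2)\in U\times V$. Its mean is $\mu=Dab/d$.

*Case $\mu\ge d$.* The centered summands are bounded by 2, and their variances sum to at most $\mu$. Bernstein's inequality gives
$$\Pr\big[|Z|>20\sqrt{\mu d}\big]\le2e^{-13d}.$$
There are at most $576^d\le e^{7d}$ choices of the arguments. Since $\sqrt{\mu d}=\sqrt{Dab}$, a union bound proves (6) in this case.

*Case $\mu<d$.* Here we use $|Z|\le M+\mu$ and $\mu\le\sqrt{Dab}$. A Chernoff bound gives
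$$\Pr[M\ge6\mu+10b\ell]\le2^{-10b\ell}.$$
At most $(d+1)^{2b}$ pairs of supports have larger size $b$. So, with probability $1-o(1)$, this event occurs for none of them. The first statement of the lemma also gives $M\le2Da$. Hence
$$|Z|\le7\mu+\min(2Da,10b\ell)\le\big(7+\sqrt{20\ell}\big)\sqrt{Dab},$$
which proves (6).

By multilinearity, (6) extends to $z^j\in[-1,1]^d$. Any unit vector $v$ equals $\int_0^1v^{(h)}\,\mathrm dh$, where $v^{(h)}_i=\mathrm{sign}(v_i)\mathbb 1[|v_i|>h]$. Moreover,
$$\int_0^1\|v^{(h)}\|\,\mathrm dh\le\int_0^1\min(\sqrt d,1/h)\,\mathrm dh\le\ell.$$
Thus $|Z|\le20\ell^{5/2}\sqrt D$ for all unit $v,w$ and all $z^j\in[-1,1]^d$.

The same bound holds for each of the 56 ordered pairs of positions. Rescaling the six remaining arguments to lie in $Q$, we conclude that on $Q$
$$\|\nabla^2(T-\bar T)\|\le56\cdot20\,\ell^{17/2}/L\le1/4.\qquad\blacksquare$$

### B.2 Proof of Theorem 11

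**(a)** In both models $\|\Phi\|\le\kappa$, and $\|\bar\theta(z)\|\le\ell$ on $Q$. So (5) and Lemma 15 give the first condition of regularity.

For the second condition, let $v$ be a uniform unit vector. Then $\mathbb E\|\bar\theta(\sqrt d\,v)\|^{16}=O(d^{-8})$, so (4) gives $\mathbb E\,T(\sqrt d\,v)^2\le2d/L^2$. Apply Markov's inequality twice. Except with probability $400/L^2$ over $T$, at most $0.5\%$ of directions have $|T(\sqrt d\,v)|>\sqrt d$. Finally, $2\sqrt d\,v\in Q$ for all but an $o(1)$ fraction of directions.

**(b)** For $z\in W$ we have $|\langle\bar\theta(z),u_{\pm\alpha}\rangle|\le\zeta$. The two coordinates of $\bar\theta(z)$ are then at most $\zeta/\cos\alpha$ and $\zeta/\sin\alpha$ in absolute value. Hence $\|\bar\theta(z)\|\le2\zeta/\alpha=1/\Lambda$. By (5), $\|\nabla^2\bar T(z)\|\le56/\Lambda^5\le1/4$. Lemma 15 finishes the proof.

**(c)** With probability $1-o(1)$, we have $x^0\in Q$ and $\big|\|x^0\|^2-d\big|\le d^{0.6}$. By the law of large numbers, $\langle p^0,x^0\rangle/d$ converges in probability to
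$$\mathbb E[R_1]\cdot\mathbb E[(p_1^0)^2]=\sqrt{\pi/8}.$$
The eighth power of this number exceeds $0.023$. Condition on $(\theta,R)$ and apply (4) with Chebyshev's inequality. With probability $1-o(1)$, we get $T(x^0)\ge0.02\,\kappa d/L=2\beta d$. Since $\rho^2\ge1-\beta$ and $\rho^8\ge0.9$,
$$F(\rho x^0)\ge-\tfrac12\beta d-d^{0.6}+1.8\beta d\ge\beta d.$$

**Relative entropy.** The variables $\theta$, $R$ and the tuples $e$ have the same law in both models. A sign of mean $b$ has relative entropy at most $b^2$ with respect to a uniform sign. The total is therefore at most $m\kappa^2/D=\kappa^2d$. ∎

## C Pseudocode and analysis of Simulate

### C.1 Expanding the backdoor around each point

Let $\Phi$ and $P$ be the backdoored form and polynomial. Fix $\omega\in\{-\alpha,0,\alpha\}$, and write $u=u_\omega$ and $u^\perp=u_{\omega+\pi/2}$. Let $a_j$ be the value of $\Phi$ on $j$ copies of $u^\perp$ and $8-j$ copies of $u$. Then $|a_j|\le\Lambda$.

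**Claim 16.** *We have $a_1=a_2=0$. Also, $a_0=\kappa$ if $\omega=0$, and $a_0=0$ if $\omega=\pm\alpha$.*

*Proof.* We have $P(u+hu^\perp)=\sum_j\binom8ja_jh^j$. For $\omega=0$, this is $\kappa+O(h^4)$ by (3). For $\omega=\pm\alpha$, the cubed factor in $P$ vanishes at $u$, so the expression is $O(h^3)$. ∎

### C.2 Longer equations

**Claim 17.** *From $21m$ noisy 3-XOR equations of bias $\eta$, one can produce $m$ independent equations of any prescribed lengths $j\in\{3,\dots,8\}$, up to total variation distance $o(1)$. On a planted input, they have the same secret and bias $\eta^{j-2}$. On a random input, they are random.*

*Proof.* Reserve $m$ equations as starting points. Sort the other $20m$ into $d$ buckets by their first index. To lengthen an equation $(i_1,\dots,i_j;y)$, take an unused equation $(i_j,i',i'';y')$ from bucket $i_j$ and form
$$(i_1,\dots,i_{j-1},i',i'';\,yy').$$
The factor $s_{i_j}$ cancels and the biases multiply. The new indices are uniform and independent. With infinite buckets, the output would therefore have exactly the stated law.

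That idealized process makes at most $5m$ requests, each to a fresh uniform bucket. By Chernoff bounds, except with probability $de^{-\Omega(D)}=o(1)$, every bucket receives at most $10D$ requests and holds at least $10D$ equations. ∎

### C.3 The simulator

**Algorithm 2: Simulate$(\omega)$**

1. For each $i\in[d]$, draw $\varphi_i$ uniformly from $[0,\pi]$, and draw $R_i$ as the length of a standard Gaussian in $\mathbb R^2$. Set $p_i=\cos\varphi_i$, $q_i=\sin\varphi_i$ and $x_i=R_ip_i$.
2. Generate $m$ pairs $(e,\xi)$, each as follows. Draw $J$ uniformly from the 256 subsets of $[8]$.
   - If $|J|\ge3$, take a fresh equation of length $|J|$ from Claim 17, with sign $y$. Put its indices in the positions $J$ of $e$, and fill the other positions uniformly. Draw $\xi$ with mean
   $$\frac{256\,a_{|J|}}{\sqrt D\,\eta^{|J|-2}}\;y\prod_{k\in J}q_{e_k}\prod_{k\notin J}p_{e_k}.$$
   - If $J=\emptyset$, draw $e$ uniformly, and draw $\xi$ with mean $256\,a_0\prod_kp_{e_k}/\sqrt D$.
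   - Otherwise, draw $e$ and $\xi$ uniformly.
3. Form $T$ from these pairs as in Definition 7, and return $(T,p,x)$.

*Proof of Theorem 12.* The choice of $D$ ensures that all the means lie in $[-1,1]$. At a cost of $o(1)$, assume that the equations from Claim 17 have exactly the stated law.

Suppose the input is planted with secret $s$. Define
$$\theta_i=p_iu+s_iq_iu^\perp.$$
These vectors are independent and uniform on the unit circle. For them, $p=p^\omega$ and $x=x^\omega$. Given $s$, $\varphi$ and $R$, the pairs $(e,\xi)$ are independent, and each $e$ is uniform and independent of its set $J$. Averaging over $J$ and $y$, and using $a_1=a_2=0$, we obtain
$$\mathbb E[\xi\mid e,s,\varphi]=\frac1{\sqrt D}\sum_{J\subseteq[8]}a_{|J|}\prod_{k\in J}s_{e_k}q_{e_k}\prod_{k\notin J}p_{e_k}=\frac{\Phi(\theta_{e_1},\dots,\theta_{e_8})}{\sqrt D}.$$
This is the backdoored model.

If the input is random, only $J=\emptyset$ contributes. The conditional mean is then $a_0\prod_kp_{e_k}/\sqrt D$. By Claim 16, this is the null model for $\omega=\pm\alpha$ and the tilted model for $\omega=0$. ∎

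## D Convex functions and constant error

### D.1 Proof of Corollary 2

Let $\pi$ be the coordinatewise projection onto $Q$. By the first statement of Lemma 15, with probability $1-o(1)$ we have
$$|\partial_iF|\le\ell+16\sqrt D\,\ell^7/L\le D\quad\text{on }Q\text{, for all }i.$$
Assume this holds. Define
$$f(z)=\frac{F(\pi z)+D\|z-\pi z\|_1}{D\sqrt d}.$$
For a nonempty convex set $U\subseteq Q$ on which $F$ is convex, also define
$$f_U(z)=\inf_{w\in U}\frac{F(w)+D\|z-w\|_1}{D\sqrt d}.$$
The function $f_U$ is convex and 1-Lipschitz.

For $w\in Q$ we have $\|z-w\|_1=\|z-\pi z\|_1+\|\pi z-w\|_1$. Also, $F$ is $D$-Lipschitz on $Q$ in the norm $\|\cdot\|_1$. Hence $f_U(z)=f(z)$ whenever $\pi z\in U$.

Modify Algorithm 1 as follows. Answer examples and queries with $f$, and test $\pi z$ for the alarm at every labeled point $z$. If the learner returns a function $h$, set $C=\{z:h(z)\le t/D\}$.

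In the backdoored model, if neither outer branch raises an alarm, the run coincides with a run on the convex target $f_W$. The planted case of Section 3.1 is thus unchanged.

When $T$ is regular, $f=f_Q$ is a valid target. Since $t$ is uniform in $[4,5]$,
$$\mathbb E_t\,\gamma(Q\cap(C\triangle K))\le D\,\|h-f\|_{L^1(\gamma)}.$$
Choose the constant in the corollary so that the learner's error is at most $c_0\beta^2/(100D)$. By Markov's inequality, a run in the null or tilted model is then good with probability at least $0.89-o(1)\ge0.88$. The random case of Section 3.1 is also unchanged. ∎

### D.2 Proof of Theorem 3

Let $L$ be a large absolute constant. Define $\kappa,\beta,\alpha,\rho,\Lambda,\zeta$ from $L$ as before, so that they are now constants. Set $\varepsilon_0=c_0\beta^2$ and $\lambda=256\Lambda$. Let $Q$ be the ball of radius $2\sqrt d$ about the origin.

Replace Definition 7 by the following. Given $\theta$, let $G$ be an order-8 tensor with independent entries
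$$G_e\sim\mathcal N\big(d^{-7/2}\Phi(\theta_{e_1},\dots,\theta_{e_8}),\,1\big),$$
and set $T(z)=\langle G,z^{\otimes8}\rangle/(Ld^{7/2})$.

**Properties of the models.** Equations (4) and (5) still hold. By a net argument, with probability $1-o(1)$ the centered tensor is $O(\sqrt d)$ on all 8-tuples of unit vectors. So $\|\nabla^2(T-\bar T)\|=O(1/L)\le1/4$ on $Q$.

The proof of Theorem 11(a)–(c) now applies, using $\|\bar\theta(z)\|\le2$ on $Q$. The failure probability in part (a) becomes $400/L^2+o(1)\le0.01$. The relative entropy of the tilted model is $\frac12\kappa^2d^{-7}\|p^0\|^{16}\le\kappa^2d$.

**Simulation.** Draw $p,q,x$ as in Algorithm 2. For $J\subseteq[8]$ with $|J|\ge3$, define a linear map from order-$|J|$ tensors to order-8 tensors by
$$(A_JY)_e=Y_{e_J}\prod_{k\in J}q_{e_k}\prod_{k\notin J}\frac{p_{e_k}}{\sqrt d}.$$
Each $A_J$ has operator norm at most 1. By the choice of $\lambda$, so does the map
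$$A(Y_3,\dots,Y_8)=\lambda^{-1}\sum_{|J|\ge3}a_{|J|}A_JY_{|J|}.$$
With a fresh standard Gaussian tensor $G'$, output
$$G=A(Y_3,\dots,Y_8)+(I-AA^*)^{1/2}G'+a_0d^{-7/2}p^{\otimes8}.$$
Its noise is a standard Gaussian tensor. By the expansion in Appendix C.3, its mean is that of the backdoored model when the input is spiked. On pure noise, its mean is that of the null model for $\omega=\pm\alpha$, and of the tilted model for $\omega=0$. Thus the conclusion of Theorem 12 holds exactly.

**Conclusion.** Since $\|z\|^2\le4d$ on $Q$, an alarm in the null model has probability at most $2Ne^{-\zeta^2d/8}$. This is $o(1)$ when $N\le2^{cd}$ and $c$ is small enough. The rest of Section 3.1 applies as written and gives advantage $1/10$. ∎
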